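\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\A{\mathbb{A}}\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\OO{\mathcal{O}}\def\F{\mathcal{F}}\def\G{\mathcal{G}}\def\K{\mathcal{K}}
\def\LL{\mathcal{L}}\def\NN{\mathcal{N}}\def\II{\mathcal{I}}
\def\Sy{\mathfrak{S}}
\def\sG{\mathsf{G}}\def\sT{\mathsf{T}}\def\sH{\mathsf{H}}\def\pp{\mathsf{p}}
\def\bC{\overline{C}}\def\bJ{\overline{J}}\def\bF{\overline{\mathcal{F}}}
\def\End{\mathrm{End}}\def\Hom{\mathrm{Hom}}\def\Sym{\mathrm{Sym}}
\def\Fl{\mathrm{Fl}}\def\FT{\mathrm{FT}}\def\Kos{\mathrm{Kos}}

\title{A categorification of the $PSU(N)$ Witten--Reshetikhin--Turaev invariants}
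\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For coprime $N,k\geq 2$, we attach to every closed oriented $3$-manifold a finite-dimensional graded vector space whose Euler characteristic is its $PSU(N)$ Witten--Reshetikhin--Turaev invariant at level $k$.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

\subsection{Motivation}
The Witten--Reshetikhin--Turaev (WRT) invariant of a $3$-manifold is a sum of colored polynomials of a surgery link, evaluated at a root of unity \cite{RT}. The problem of categorifying it goes back to Crane and Frenkel \cite{CF}. Besides link homology, a solution needs a categorical meaning for the root of unity, and a categorical Kirby color that makes the homology independent of the surgery link.

Khovanov's hopfological algebra \cite{Kh} addresses the first point. It has produced categorifications, at prime roots of unity, of quantum $\mathfrak{sl}_2$ \cite{EQ}, of tensor product representations \cite{KQS,QS} and of colored Jones polynomials \cite{QRSW}. Khovanov, Qi and Sussan \cite{KQS} name the $3$-manifold invariants as the goal of this program. As to the second point, Hogancamp, Rose and Wedrich \cite{HRW} found a Kirby color for Khovanov homology that is invariant under handle slides. It computes the $4$-manifold invariants of \cite{MWW}, which are infinite-dimensional in general.

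In this paper we settle both points for the $PSU(N)$ invariants. We use no $p$-differential, but we keep one feature of $p$-complexes: the square of the homological shift is a grading shift. This relation arises in characteristic zero when $\mathfrak{sl}_N$ link homology is deformed along the plane curve $x^N=y^k$. The Kirby color is then the structure sheaf of the compactified Jacobian of that curve.

\subsection{Summary of contents}
Fix coprime integers $N,k\geq 2$ and put
\[
r=N+k,\qquad g=\tfrac12(N-1)(k-1),\qquad \Gamma=(\Z h\oplus\Z w)/(2h-rw).
\]
Here $h$ is the homological degree and $w$ is the weight. For a primitive $r$th root of unity $\zeta$, the Euler characteristic $\chi_\zeta$ of a $\Gamma$-graded space counts a line of degree $ih+aw$ as $(-1)^i\zeta^a$.

Section \ref{sec-curve} collects the geometry of the curve $C:x^N=y^k$, of its completion $\bC$, and of its compactified Jacobian $\bJ$ with theta bundle $\Theta$. In Section \ref{sec-link} we attach to a link with $m$ components a $\Gamma$-graded complex on $\A^m$. In Section \ref{sec-infty} we extend it to $(\PP^1)^m$. The extension depends on the framing. It is defined by truncating in the grading, and this makes it functorial.

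Section \ref{sec-blow} contains the key step. We cable each component $2g$ times, take the symmetric part of the hypercohomology, and prove invariance under blow-ups along parallel strands. In Section \ref{sec-main} we deduce invariance under all Kirby moves and compute the Euler characteristic.

\begin{thm*}[\ref{mainthm}]
Every closed connected oriented $3$-manifold $M$ has a finite-dimensional $\Gamma$-graded homology $H_{N,k}(M)$, well defined up to isomorphism, such that
\[
\chi_\zeta\big(H_{N,k}(M)\big)=\tau^{PSU(N)}(M;\,q=\zeta^N)
\]
for every primitive $r$th root of unity $\zeta$. The construction extends to framed links in $M$. If $M$ is the $f$-surgery on the unknot, then $H_{N,k}(M)\cong H^*(\bJ,\Theta^f)$ up to a shift.
\end{thm*}

This covers all roots of unity of prime order $p\geq N+2$. For $N=2$ it covers the $SO(3)$ invariants of all odd orders $r\geq5$.

\subsection{Further comments}
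Several ingredients are borrowed. The varieties and functors of Section \ref{sec-link} are those of Cautis and Kamnitzer \cite{CK2,CK4}. The variables attached to link components, and their splitting property, appear in \cite{BS,CK4,GH}. The identification of full twists with line bundles on Hilbert schemes is due to Gorsky--Negu\c{t}--Rasmussen \cite{GNR} and Oblomkov--Rozansky \cite{OR1}, and the latter authors attach link homologies to the curves $x^ay^b=0$ in \cite{OR2}. Our gluing at infinity resembles the link surgery formula of Manolescu and Ozsv\'ath \cite{MO}. In physics, $x^N=y^k$ is the Seiberg--Witten curve of an Argyres--Douglas theory, and a relation between such theories and modular categories was proposed in \cite{DGNPY}.

We prove that the isomorphism class of $H_{N,k}(M)$ is an invariant. We do not construct maps for $4$-dimensional cobordisms.

\section{The curve and its Jacobian}\label{sec-curve}

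\subsection{Conventions}
We work over $\C$. Functors and fibre products are derived, and derived categories are regarded as stable $\infty$-categories. Throughout, $n=2g$.

Let $A=\C[x,y]/(x^N-y^k)\subset\C[s]$, where $x=s^k$ and $y=s^N$. Put $C=\operatorname{Spec}A$ and $C^\circ=C\setminus\{0\}$. Let $\bC=C\cup\{\infty\}$, where $\infty$ is a smooth point with coordinate $z=s^{-1}$. This curve has arithmetic genus $g$. The group $\Gm$ acts, and $s$ has weight one.

The differential of a $\Gamma$-graded complex has degree $h$, and signs are governed by the coefficient of $h$ modulo $2$. We write $t^a$ for the shift that raises weights by $a$, so that $[-2]=t^r$. On a $\Gm$-variety such complexes are glued from dg modules on invariant affine open sets. The \emph{total degree} of $ih+aw$ is $a+ir/2$.

\subsection{Lattices}
Let $E$ be a free $\C[y]$-module of rank $N$. Let $Q_d$ be the smooth variety of submodules of colength $d$. Let $Y_d\to\A^d$ be the variety of chains $E=E_0\supset\dots\supset E_d$ in which $\LL_a=E_{a-1}/E_a$ is a line supported at $y=y_a$. Put $T_d=E_0/E_d$.

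Set $\pp=\prod_a(y-y_a)$, and let $\sH$ be the vector bundle $\End(E)/\pp$ over $\A^d$. A point $\psi$ of $\sH$ defines a vector field on the corresponding fibre of $Y_d$. Let $\Kos_d$ be the Koszul complex of this field on $Y_d\times_{\A^d}\sH$.

\begin{lem}\label{lem-ginz}
\begin{enumerate}
\item[(1)] The direct image of $\Kos_d$ on $\sH$ is free. A basis is given by the monomials $\prod x_a^{b_a}$ with $0\leq b_a<N$, where $x_a$ is the eigenvalue of $\psi$ on $\LL_a$.
\item[(2)] Its direct image $\mathcal S_d$ on $Q_d\times\sH$ is a sheaf without torsion over $\A^d$. The permutation action of $\Sy_d$ over the locus of distinct $y_a$ extends to $\mathcal S_d$.
\end{enumerate}
\end{lem}
\begin{proof}
For $d=1$ the direct image on $\sH$ is $\OO[x]/\det(x-\psi)$, and (1) follows by induction.

For (2), let $\mathfrak b\subset\mathfrak{gl}_d$ be a Borel subalgebra, with nilradical $\mathfrak n$ and group $B$. Then $Y_d$ is the quotient by $B$ of the set of pairs $(b\in\mathfrak b,\ v:\C^N\to\C^d)$ such that the image of $v$ generates $\C^d$ under $b$. The vertical tangent bundle is the cokernel of the injection
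\[
\mathfrak b\to\mathfrak n\oplus\Hom(\C^N,\C^d),\qquad b'\mapsto([b',b],b'v).
\]
So the derived zero scheme of $\psi$ is given by the equations $[b',b]=0$ and $b'v=v\psi$. The second equation is linear and surjective in $\psi$, so it defines an affine bundle. By Ginzburg's theorem \cite{Gi}, the direct image of the Koszul complex of the first equation on $GL_d\times^B\mathfrak b^2$ is the structure sheaf of the normalized isospectral commuting variety. That variety is irreducible, dominates $\A^d$, and carries an action of $\Sy_d$.
\end{proof}

From now on $E=A$, and $\phi\in\End(E)$ is multiplication by $x$. The $\phi$-stable submodules are the ideals of $A$.

\subsection{The compactified Jacobian}
Let $\bC^{[d]}$ be the Hilbert scheme of $d$ points. The compactified Jacobian $\bJ$ is an integral projective Gorenstein variety of dimension $g$ with trivial dualizing sheaf \cite{Ar}. The map $\bC^{[d]}\to\bJ$, $\II\mapsto\II(d\infty)$, is a projective bundle for $d\geq 2g-1$ \cite{AK}.

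We linearize the theta bundle $\Theta$ trivially at the origin. Up to a weight shift, its pullback to $\bC^{[d]}$ is $\det T_d\otimes\OO((d+g-1)\infty)$, where $\infty$ denotes the divisor of subschemes containing that point. For $d\geq g$ the space
\[
A_d=H^0\big(\bC,\OO((d+g-1)\infty)\big)
\]
is spanned by the $d$ lowest powers of $s$ in $A$. The canonical section $\vartheta$ of $\Theta$ pulls back to the determinant of $A_d\to T_d$.

Let $\Fl_{j,d}$ be the fibre product of the nested Hilbert schemes $\bC^{[a,a+1]}$ for $j\leq a<j+d$. The scheme $\bC^{[a,a+1]}$ has the expected dimension $a+1$, since the punctual nested Hilbert scheme of the plane has dimension $a$ \cite{Ch}. Hence, away from $\infty$, the fibre of $\Fl_{j,d}$ over $\II\in C^{[j]}$ is the derived zero scheme of $\phi$ on the variety $Y_d$ built from $\II$. Near $\infty$ it is the product of a smaller such scheme and a power of $\bC$. Thus Lemma \ref{lem-ginz}(2) gives an action of $\Sy_d$ on the direct image of $\OO_{\Fl_{j,d}}$ under the map that forgets the intermediate ideals.

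For $j=0$ this direct image is the restriction $\mathcal P_d$ of the Procesi bundle to $\bC^{[d]}$ \cite{Gi}. Indeed, in this case the equation $b'v=v\phi$ cuts out $C^{[d]}$ in $\mathrm{Hilb}^d(\C^2)$. The invariants of $\mathcal P_d$ are $\OO$, and its anti-invariants are $\det T_d$.

\begin{lem}\label{lem-flag}
The direct image of $\OO_{\Fl_{j,d}}$ on $\bC^{[j]}\times\bC^d$ is $\OO$. If $j\geq 2g-1$, then so is its direct image on $\bJ\times\bC^d$, where $\bJ$ records the last ideal.
\end{lem}
\begin{proof}
Each step is pulled back from the scheme of colength one inclusions $\II'\subset\II$ with $\II\in\bJ$. By Lemma \ref{lem-ginz}(1), the map from this scheme to $\bJ\times\bC$ that records $\II$ sends $\OO$ to $\OO$. Duality of torsion-free sheaves exchanges $\II$ and $\II'$, so the same holds for the map that records $\II'$. Now iterate, using for the second claim that $\bC^{[j]}\to\bJ$ is a projective bundle.
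\end{proof}

Let $\mathcal W_e$ be the direct image on $C^{[j]}$ of $\Theta^e$, pulled back to $\Fl_{j,n}$ through the last ideal. The next result is the source of invariance under blow-ups.

\begin{prop}\label{prop-geom}
For all $j\geq0$ and $e\in\Z$, the natural map $R\Gamma(\bJ,\Theta^e)\otimes\OO\to\mathcal W_e^{\Sy_n}$ is an isomorphism.
\end{prop}
\begin{proof}
By Haiman's theorem \cite{Ha}, the functor $R\Gamma(\mathcal P_j\otimes-)$ is an equivalence from the derived category of $\mathrm{Hilb}^j(\C^2)$ to the $\Sy_j$-equivariant derived category of $\C^{2j}$. So we may test the map after applying this functor.

By Lemma \ref{lem-flag}, the source becomes $R\Gamma(\bJ,\Theta^e)\otimes A^{\otimes j}$. The target becomes the cohomology of $\mathcal P_{j+n}\otimes\Theta^e$, with the first $j$ points confined to $C$ and the last $n$ points symmetrized. The action involved is the standard one, since it is so generically.

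Use $\Sy_{j+n}$ to exchange the two groups of points. Symmetrizing the first $n$ points replaces $\mathcal P_n$ by $\OO$. So we obtain the cohomology of $\Theta^e$ on the part of $\Fl_{n,j}$ over $C^j$. By Lemma \ref{lem-flag}, pullback identifies this with $R\Gamma(\bJ,\Theta^e)\otimes A^{\otimes j}$.
\end{proof}

\begin{cor}\label{cor-theta}
We have $\Lambda:=H^*(\bJ,\OO)=\Sym^nH^*(\bC,\OO)=\bigwedge^\bullet H^1(\bC,\OO)$. The section $\vartheta$ induces isomorphisms $\Lambda^0\to H^*(\bJ,\Theta)$ and $H^*(\bJ,\Theta^{-1})\to\Lambda^g$.
\end{cor}
\begin{proof}
Pull back to $\bC^{[n]}$, and apply Lemma \ref{lem-flag} to the invariants and anti-invariants of $\mathcal P_n$. This computes $\Lambda$ and gives $H^*(\bJ,\Theta)=\bigwedge^nA_n=\C\vartheta$. The last claim follows by Serre duality.
\end{proof}

\section{A deformation of link homology}\label{sec-link}

\subsection{Cups, caps and crossings}
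Fix a finite set $I$ of labels, with variables $y_i$ for $i\in I$. Let $X_d\to\A^I$ be the variety of chains of lattices
\[
A=E_0\supset E_1\supset\dots\supset E_d=E_d'\subset\dots\subset E_1'\subset E_0'.
\]
Each step has colength one and is supported at the point $y_i$ given by its label. The two halves carry the same labels, up to order. The variety $X_d$ is an iterated $\PP^{N-1}$-bundle.

Let $\sG\to\A^I$ be the smooth variety of submodules of $\pp^{-1}E_0$ having the same colength as $E_0$, and let $o$ be the section $E_0$. We enlarge $\pp$ by further factors $y-y_i$ when necessary. The lattice $E_0'$ defines a map $X_d\to\sG$, and $X_0=o$. All our functors are $\Gm$-equivariant and linear over $\sG$. In other words, they are given by kernels on fibre products over $\sG$ \cite{BFN}.

If the two innermost steps have the same label, the locus $E_d=E_d'$ in $X_{d+1}$ is a projective bundle over $X_d$. Let $\iota$ be its inclusion and $\pi$ its projection. We put $\cup=\iota_*\pi^*$, and we let $\cap=\pi_*\iota^!$ be the right adjoint.

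For two adjacent steps at points $u$ and $v$, let $Z$ be the smooth correspondence
\[
F_0\supset_uF_1\supset_vF_2,\qquad F_0\supset_vF_1'\supset_uF_2 .
\]
The divisor $u=v$ in $Z$ has two components. They are $\Delta$, where $F_1=F_1'$, and $\Sigma$, where $y$ acts on $F_0/F_2$ by a scalar. On the descending half, let $\sigma_a$ and $\sigma_a^{-1}$ have the kernels $\OO_Z(\Sigma)$ and $\OO_Z$. On the ascending half, let $\bar\sigma_a$ and $\bar\sigma_a^{-1}$ have the kernels $\OO_Z$ and $\OO_Z(\Sigma)$. When labels coincide, functors and isomorphisms between them are defined by base change from distinct labels.

\begin{lem}\label{lem-rel}
\begin{enumerate}
\item[(1)] The $\sigma_a$ and the $\bar\sigma_a$ generate two commuting braid group actions $b\mapsto b$ and $b\mapsto\bar b$.
\item[(2)] If $b$ is a braid on the last $l$ strands, then $b\bar b\,\cup^l\cong\cup^l$ and $\cap^l\,b\bar b\cong\cap^l$.
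\item[(3)] On $X_d$ we have $\cap\,\sigma_d\,\cup\cong\mathrm{Id}$ and $\cap\,\sigma_d^{-1}\,\cup\cong t^{-N(N-1)}[2-2N]$.
\item[(4)] On $X_d$ we have $\cap\,\sigma_d\bar\sigma_d\,\cup\cong\cup\,\cap$.
\end{enumerate}
\end{lem}
\begin{proof}
In each basic relation, one of the two kernels is a sheaf up to shift. So an isomorphism of ordinary kernels lifts uniquely to the fibre product over $\sG$.

(1) The crossings are base changes of the kernels of Bezrukavnikov and Riche on the Grothendieck--Springer resolution of $\mathfrak{gl}_d$. They satisfy the braid relations by \cite[Section 1]{BR}.

(2) The functors $\sigma_a\cup^l$ and $\bar\sigma_a^{-1}\cup^l$ have the same kernel. Take adjoints for the second claim.

For the remaining parts, note that $Z$ is the blow-up, with exceptional divisor $\Delta$, of each of
\[
P=\{F_1\supset_vF_2\subset_uF_1'\},\qquad P'=\{F_1\subset_uF_0\supset_vF_1'\}
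\]
along the locus $F_1=F_1'$, which has codimension $N$. This is a standard flop.

(3) Let $\mathcal M$ be the kernel of the crossing. We must take its $!$-pullback along the center of the blow-up in $P$, and push forward along the choice of $F_2$. A shift by $t^N[1]$ then compensates for the $!$-restriction to $u=v$. The pullback has cohomology $\mathcal M(\Delta)|_\Delta\otimes\bigwedge^a\mathcal X$ in degree $a+1$, where $\mathcal X$ is the excess bundle. On the fibres $\PP^{N-1}$ we have $\OO(\Delta)=\OO(-1)$ and $\mathcal X=\OO(-1)^{N-1}$.

If $\mathcal M=\OO(\Sigma)$, only $a=0$ contributes, and we get $\OO$. If $\mathcal M=\OO$, only $a=N-1$ contributes, and we get $\pi_*\det\NN[1-N]$. Here $\NN\cong t^{-N}\Omega^1_\pi$ is the normal bundle of $\iota$. This is the stated shift.

(4) The kernel of the left side is the direct image on $P'\times P'$ of $\OO(\Sigma)\otimes\det\NN[1-N]$ from $Z\times_PZ$. Let $\NN'$ be the normal bundle for the cap on the right side. Up to a common weight,
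\[
\det\NN=(F_1'/F_2)^{-N}\otimes\det F_2|_u,\qquad \det\NN'=(F_0/F_1)^{-N}\otimes\det F_1|_u .
\]
The map $F_1'/F_2\to F_0/F_1$ vanishes on $\Delta$, and the map $\det F_2|_u\to\det F_1|_u$ vanishes on $\Delta+\Sigma$. Hence
\[
\OO(\Sigma)\otimes\det\NN=\OO((N-1)\Delta)\otimes\det\NN'=\omega_{Z/P}\otimes\det\NN'.
\]
So, apart from the factor $\det\NN'[1-N]$, we have the kernel of the flop functor followed by its right adjoint. This is the diagonal, because a standard flop gives an equivalence \cite{BO}.
\end{proof}

Over the locus where labels in different blocks of a partition of $I$ take different values, the varieties and functors above are products over the blocks. There the crossings between different blocks are identities. We scale the isomorphisms (1), (2) and (4) so that they are the tautological ones where all $y_i$ are distinct. In (1) a constant suffices, because the tautological identification extends to the regular locus, which surjects onto the base. We fix the isomorphisms (3) once and for all.

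\begin{lem}[Rigidity]\label{lem-rigid}
Let $F$ be obtained from $\cup^a\cap^b$, with $a,b\geq0$, by composing with crossings on either side. Over any open subset of $\A^I$, the space of endomorphisms of $F$ is discrete and consists of functions on that subset.
\end{lem}
\begin{proof}
Crossings are equivalences. The kernel of $\cup^a\cap^b$ is a shifted line bundle on a variety that is smooth and proper over $\A^I$, with connected fibres.
\end{proof}

Thus two isomorphisms between such functors agree as soon as they agree generically, and all higher homotopies are unique. In particular, the isomorphisms of Lemma \ref{lem-rel} are compatible with the product decompositions, with all higher homotopies.

\subsection{The Higgs field}
The tangent bundle of $\sG$ along $o$ is $\sT=\pp^{-1}\End(E_0)/\End(E_0)$. It is dual to $\sH$ under the pairing $\operatorname{Res}\operatorname{tr}(\xi\psi)\,dy$. The Hochschild--Kostant--Rosenberg isomorphism identifies $o\times_\sG o$ with $\sT[-1]$. It is natural in pointed smooth schemes and compatible with products.

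An endofunctor $\G$ of $X_0$ has a kernel on $\sT[-1]$. Its Koszul dual $\mathbb K(\G)=R\Hom(\mathrm{Id},\G)$ is a dg module over $\Sym(\sT[-2])$, which we regard as a complex on $\sH$. It is perfect when the kernel is coherent. Since $\phi\,dy$ has weight $r$, the restriction to the section $\phi$ of $\sH$ is $\Gamma$-graded.

\begin{defn}
Let $\beta$ be a braid on $d$ strands, labeled by the set $I$ of components of its closure. We put
\[
\F^\circ(\beta)=\phi^*\,\mathbb K(\cap^d\beta\,\cup^d).
\]
This is a perfect $\Gamma$-graded complex on $\A^I$.
\end{defn}

A neighborhood of $o$ in $\sG$ is isomorphic to $\sT$, via $\xi\mapsto(1+\xi)E_0$ with $\xi$ a matrix vanishing at $y=\infty$. So $\phi$ defines a function $W$ on it. By linear Koszul duality \cite{Is}, $\F^\circ(\beta)$ is the complex of morphisms from $\OO_{Y_d}$ to $\beta\OO_{Y_d}$ among matrix factorizations of $W$ on $X_d$. Here $Y_d\subset X_d$ is the locus where the two halves agree.

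\begin{lem}\label{lem-kos}
\begin{enumerate}
\item[(1)] A point of $X_d$ over $o$ is a fibrewise critical point of $W$ if and only if $\phi$ preserves all of its lattices.
\item[(2)] Before the direct image from $Y_d$ is taken, $\mathbb K(\cap^d\cup^d)$ is the complex $\Kos_d$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Vertical tangent vectors are spanned by those that apply an endomorphism $\xi$ of one lattice to all later lattices. On such a vector, $dW$ takes the value $\operatorname{Res}\operatorname{tr}(\xi\phi)\,dy$. The endomorphism ring of a lattice is its own annihilator under this pairing.

(2) Let $\NN$ be the normal bundle of $Y_d$ in $X_d$. The complex in question is the Koszul complex of the map $\sH\to\NN^*$ transposed to $\NN\to\sT$. By the proof of (1), this map has the same pointwise kernel as the action map $\sH\to T_{Y_d/\A^d}$. The two targets have equal rank. For distinct labels, the action map is onto wherever $T_d$ is a cyclic $\C[y]$-module, which is the case off codimension two. So the two maps are identified there, and hence everywhere.
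\end{proof}

Let $\FT_D$ be the full twist on the first $D$ strands.

\begin{lem}\label{lem-JM}
There is a transformation $t^{N\binom D2}\FT_D\to\det T_D$, generically given by the section $1\wedge y\wedge\dots\wedge y^{D-1}$. It commutes with braids on these strands. It is compatible with the product decompositions, up to the factors $y_a-y_b$ of that section. Inserted anywhere in a closed diagram, it induces an isomorphism on $\phi^*\mathbb K$.
\end{lem}
\begin{proof}
Since $\OO_Z(\Delta)=(F_0/F_1)\otimes(F_1'/F_2)^{-1}$, multiplication by $u-v$ gives $t^N\sigma_a\LL_a\sigma_a\cong\LL_{a+1}$. So $\det T_D$ is a word for $\FT_D$ with $D$ copies of $\LL_1$ inserted. The section $1\in A$ of $\LL_1$ now defines the transformation. This section is nonzero at all critical points, since $1$ lies in no proper ideal. So it is invertible on matrix factorizations supported over $o$.

The kernel of the inverse half twist is the structure sheaf of a Cohen--Macaulay variety \cite[Section 2]{BR}, and the kernel of the half twist is its dual. So, for distinct labels, transformations $\FT_D\to\det T_D$ are maps between torsion-free sheaves. They form a discrete space and are determined generically. This gives the compatibilities.
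\end{proof}

We also need a relative version of $\mathbb K$. Let $\sG_j$, $\sT_j$ and $\sH_j$ be defined over $Q_j$ from the lattice $E_j$, in place of $E_0$. Let $X_j^+$ be defined like $X_j$, except that the ascending half starts at an arbitrary point of $\sG_j$. A kernel on $\sT_j[-1]$, or equivalently a complex on $\sH_j$, gives an endofunctor of $X_j$ by base change along $X_j^+\to\sG_j$. We call such functors \emph{central}. They, and the morphisms between them, commute with the braids on both halves of $X_j$. For example, $\cap^l\,\mathcal M\,\cup^l$ is central when $\mathcal M$ is a monomial in $\det T_j,\LL_{j+1},\dots,\LL_{j+l}$.

\subsection{Factorization}
\begin{defn}
A \emph{system} on $I$ consists of perfect $\Gamma$-graded complexes $\F_S$ on $\A^S$ for $S\subset I$, with $\F_\emptyset=\C$, and of isomorphisms $\F_{S\sqcup S'}\cong\F_S\boxtimes\F_{S'}$ over the locus where $y_i\neq y_j$ for all $i\in S$ and $j\in S'$. These are required to be associative and commutative, with all higher homotopies.

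The system has \emph{type} $(l_{ij})$ if there are identifications $H(\F_{\{i\}})[y_i^{-1}]\cong\C[s_i^{\pm1}]$ with the following property. For every $S$, the cohomology of $\F_S$ over $\Gm^S$ is torsion-free, and factorization identifies it with
\[
\prod_{\{i,j\}\subset S}(s_i-s_j)^{l_{ij}}\cdot\C[s_i^{\pm1}:i\in S].
\]

A \emph{morphism with coefficients} is a family of maps $f_S:R_S\otimes\F_S\to\F'_S$ compatible with factorization. Here the $R_S$ are finite-dimensional spaces graded by weight, with $R_\emptyset=\C$ and with coassociative, cocommutative maps $R_{S\sqcup S'}\to R_S\otimes R_{S'}$.
\end{defn}

Let $\beta_S$ be the sub-braid of $\beta$ with labels in $S$. The complexes $\F^\circ(\beta_S)$ form a system. Indeed, over the loci in question the diagram defining $\cap^d\beta\cup^d$ is a product, the product of the varieties $\sG$ is \'etale over $\sG$ near $o$, and the covector $\phi$ is a sum of residues.

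We renormalize this system. Let $l_{ij}$ be the linking numbers. Let the $i$th component have $m_i$ strands and writhe $\mathrm{wr}_i$. Put
\begin{equation}\label{eqn-nu}
\F(\beta)_S=t^{\nu(S)}\F^\circ(\beta_S),\qquad
\nu(S)=\frac{(N-1)k}2\sum_{i\in S}(\mathrm{wr}_i-m_i+1)+N\sum_{\{i,j\}\subset S}l_{ij}.
\end{equation}
Order $I$, and multiply each factorization isomorphism by $(y_i-y_j)^{l_{ij}}$ for every pair $i<j$ that it separates. A change of order introduces signs, which we absorb into one-dimensional coefficients.

\begin{prop}\label{prop-link}
The system $\F(\beta)$ is an invariant of the closure of $\beta$, and it has type $(l_{ij})$.
\end{prop}
\begin{proof}
Invariance under conjugation follows from Lemma \ref{lem-rel}(1) and (2). Invariance under stabilization follows from Lemma \ref{lem-rel}(3), since $t^{-N(N-1)}[2-2N]=t^{(N-1)k}$. We determine the type in three steps, working with $\F^\circ$.

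First give the strands distinct labels and work over $\Gm^d$. By Lemma \ref{lem-kos}, the matrix factorization $\OO_{Y_d}$ has endomorphism algebra $\OO((C^\circ)^d)$, which is \'etale over the base. The same is then true of $\beta\OO_{Y_d}$. \'Etale locally, both objects split into summands with scalar endomorphisms.

Each fibre has finitely many critical points over $o$, so each summand is supported at one point of each fibre. By continuity from the locus of distinct $y_a$, the two halves of this point differ by the permutation of $\beta$. At a critical point lying on $Y_d$, the function $W$ is nondegenerate: it vanishes on the half-dimensional subvariety $Y_d$, and $dW$ is a transverse section of $\NN^*$. So at such a point there is, up to shift, only one object with scalar endomorphisms. After identifying labels, it follows that the cohomology of $\F^\circ(\beta)$ over $\Gm^I$ is a line bundle on $(C^\circ)^I$, of a single parity.

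Next, the exact sequence
\begin{equation}\label{eqn-skein}
0\to t^N\OO_Z(\Sigma)\xrightarrow{\,u-v\,}\OO_Z\to\OO_\Delta\to0
\end{equation}
shows that the ungraded Euler characteristic of a fibre of $\F^\circ(\beta)$ is unchanged by crossing changes. So it equals $N^{|I|}$, and the parity is even.

It remains to show that factorization identifies our line bundle with the one generated by
\[
\prod_{i<j}\Big(\frac{s_i-s_j}{y_i-y_j}\Big)^{l_{ij}}.
\]
Suppose that $\beta$ is a juxtaposition of braids whose closures are knots. By Lemma \ref{lem-rel}(4), $\cap^d\beta\cup^d$ is the composite of the functors of these knots. Horizontal composition of classes in $\mathrm{Ext}(\mathrm{Id},-)$ then gives a K\"unneth isomorphism on cohomology over all of $\Gm^I$. Generically it is the factorization isomorphism, so the claim holds.

Any other closed braid is reached from such a one by changing crossings between different components $i$ and $j$. For such a crossing, \eqref{eqn-skein} gives a short exact sequence on cohomology, whose last term is a line bundle on the divisor $s_i=s_j$. So the cohomologies $H_\pm$ for the two signs of the crossing satisfy $(y_i-y_j)H_+=(s_i-s_j)H_-$. The claim follows.
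\end{proof}

\section{Extension to infinity}\label{sec-infty}

\subsection{Truncation}
Let $\F$ be a system of type $(l_{ij})$, and let $a\in\Z^I$. Put
\[
c(S)=\sum_{i\in S}a_i-\sum_{\{i,j\}\subset S}l_{ij},\qquad
M_S=\prod_{\{i,j\}\subset S}(z_i-z_j)^{l_{ij}}\prod_{i\in S}z_i^{-a_i}\cdot\C[z_i:i\in S].
\]
The generator of $M_S$ has weight $c(S)$.

For $S'\subset S$, let $V_{S'}\subset(\PP^1)^S$ be the open set where the coordinates outside $S'$ are finite and differ from the coordinates in $S'$. The \emph{chart at infinity} is $\operatorname{Spec}\C[y_i^{-1}:i\in S]$, and we call its origin $\infty_S$. Its ring lies in nonpositive degrees. So dg modules over it have truncations $\tau^{\leq c}$ with respect to total degree.

\begin{prop}\label{prop-ext}
There are canonical complexes $\bF_S$ on $(\PP^1)^S$ determined by the following conditions.
\begin{enumerate}
\item[(E1)] For $S'\subsetneq S$, the restriction of $\bF_S$ to $V_{S'}$ is $\bF_{S'}\boxtimes\F_{S\setminus S'}$, compatibly with factorization.
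\item[(E2)] The sections of $\bF_S$ on the chart at infinity are the truncation $\tau^{\leq c(S)}$ of its sections on the complement of $\infty_S$ in that chart.
\end{enumerate}
Given (E1), condition (E2) is equivalent to the cohomology on the chart being $M_S$. In particular, $\bF_S$ has coherent cohomology.

A morphism with coefficients $(\F,a)\to(\F',a')$ extends canonically if each $R_S$ has weights at most $c'(S)-c(S)$. The extension respects compositions and homotopies.
\end{prop}
\begin{proof}
We use induction on $|S|$. The sets $V_{S'}$ with $S'\subsetneq S$ cover the complement of $\infty_S$, and factorization glues the complexes in (E1). On the punctured chart, the cohomology sheaf of the result is the localization of $M_S$.

If $|S|=1$, the sections on the punctured chart have cohomology $\C[s^{\pm1}]$. If $|S|>1$, the sheaf has $H^0=M_S$, in total degrees at most $c(S)$. Its only other cohomology is $H^{|S|-1}$, in total degrees at least $c(S)+|S|+(|S|-1)r/2$. A differential has total degree $r/2$, so it cannot connect the two. In both cases the truncation has cohomology $M_S$, and the discarded part is supported at $\infty_S$. This constructs $\bF_S$ and proves the equivalence.

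By induction, a morphism with coefficients is defined away from $\infty_S$. On the chart, $R_S\otimes\bF_S$ has cohomology in degrees at most $c'(S)$. So the map lifts to the truncation $\tau^{\leq c'(S)}$, and the space of lifts is contractible.
\end{proof}

We write $\mathsf C(\F,a)=R\Gamma((\PP^1)^I,\bF_I)$. Its cohomology is finite-dimensional.

\begin{lem}[Residues]\label{lem-res}
Let $i\in I$. Let $a^-$ be obtained from $a$ by lowering $a_i$ by one, and put $a^{(i)}_j=a_j-l_{ij}$ for $j\neq i$. There is an exact triangle
\[
\mathsf C(\F,a^-)\to\mathsf C(\F,a)\to\ell_i\otimes\mathsf C(\F|_{I\setminus i},a^{(i)}),\qquad \ell_i=M_{\{i\}}/z_iM_{\{i\}}.
\]
A morphism as in Proposition \ref{prop-ext} induces on the third terms the extension of the maps
\[
f_{\{i\}}\otimes f_S:R_{S\cup i}\otimes\ell_i\otimes\F_S\to\ell_i'\otimes\F'_S .
\]
\end{lem}
\begin{proof}
For $S\not\ni i$, the cone of the map between the two extensions of $\F_{S\cup i}$ is supported on $y_i=\infty$. Let $\mathcal R_S$ be its direct image on $(\PP^1)^S$. Then $\mathcal R_\emptyset=\ell_i$, and $\mathcal R_S$ restricts on $V_{S'}$ to $\mathcal R_{S'}\boxtimes\F_{S\setminus S'}$. On the chart at infinity its cohomology is $M_{S\cup i}/z_iM_{S\cup i}$, which is $\ell_i\otimes M_S$ for the vector $a^{(i)}$. So the complexes $\mathcal R_S$ satisfy the recursion of Proposition \ref{prop-ext}. The induced maps satisfy the corresponding recursion for morphisms.
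\end{proof}

\subsection{Framings and twists}\label{subsec-twist}
For a link with framings $f_i$ we take
\begin{equation}\label{eqn-a}
a_i=gf_i+\sum_{j\neq i}l_{ij}.
\end{equation}

Let us perform $e$ full twists on the first $D$ strands of a closed braid. Suppose that $d_i$ of them belong to the $i$th component, and put $d_S=\sum_{i\in S}d_i$. Then $f_i$ increases by $ed_i^2$, and $l_{ij}$ increases by $ed_id_j$.

By Lemma \ref{lem-JM} and \eqref{eqn-nu}, the new system is obtained from the old one by inserting $(\det T_D)^e$ and shifting by $t^{e\delta(S)}$, where
\[
\delta(S)=(2g-1)\sum_{i\in S}\binom{d_i}2 .
\]
The factors $y_a-y_b$ of that lemma cancel against the renormalization of the factorization. From \eqref{eqn-a} one computes that $c(S)$ increases by
\begin{equation}\label{eqn-c}
e\,\delta(S)+e\sum_{b=0}^{d_S-1}(D+g-1-b).
\end{equation}
The sum is the weight of a local generator of $\det T_{d_S}\otimes\OO((D+g-1)\infty)$ at the subscheme $d_S\cdot\infty$. In this sense \emph{a full twist is the tensor product with $\Theta$}.

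Suppose that $D\geq g$. The maps $\bigwedge^{d_S}A_D\to\det T_{d_S}$ define a morphism with coefficients from the system with $e$ twists to the system with $e+1$ twists. Its compatibility with factorization is the Laplace expansion of a determinant. By \eqref{eqn-c} it satisfies the bound in Proposition \ref{prop-ext}. We denote its extension by $\vartheta$.

\begin{lem}\label{lem-restheta}
If $D-d_i\geq g$, then the map induced by $\vartheta$ on the residue at $i$ is a nonzero multiple of $\vartheta$ for the link without the $i$th component.
\end{lem}
\begin{proof}
For degree reasons, only the wedge of the $d_i$ highest monomials of $A_D$ acts nontrivially on $\ell_i$. These are consecutive powers of $s$. So they form a basis of the functions on the subscheme $d_i\cdot c$, for any $c\in C^\circ$, and the action is nonzero. The remaining monomials span $A_{D-d_i}$.
\end{proof}

\section{Cables and blow-ups}\label{sec-blow}

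\subsection{Symmetrized cables}
Let $L\cup K$ be a framed oriented link in $S^3$, where $L=L_1\cup\dots\cup L_m$ will be the surgery link. Present it as a closed braid. Replace each $L_i$ by $n$ parallel copies, inserting full twists to account for its framing. We order the labels so that the copies of each $L_i$ are consecutive.

Let $\F$ be the system of the resulting braid, and define $a$ by \eqref{eqn-a}. Put
\[
\mathsf C(L,K)=t^{-c(I)}R\Gamma\big((\PP^1)^I,\ \bF_I\otimes\OO_{\{y_i=0\text{ for }i\in K\}}\big).
\]

For $b$ in the braid group $B_n$, place a copy of $b$ on every strand of $L_i$. The resulting braid commutes with the cabled braid. By Lemma \ref{lem-rel}(1) and (2), conjugation by it is an automorphism of $\F$ covering a permutation of the labels. By rigidity and Proposition \ref{prop-ext}, we obtain an action of $B_n^m$ on the cohomology of $\mathsf C(L,K)$. Let $\varepsilon_i$ be the average of the $n!$ positive permutation braids in the $i$th factor.

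\begin{defn}
We set $\widehat H(L,K)=H(\mathsf C(L,K))[\varepsilon_1^{-1},\dots,\varepsilon_m^{-1}]$.
\end{defn}

This is a direct summand of a finite-dimensional $\Gamma$-graded space. We will not need to know whether the action factors through $\Sy_n^m$.

\begin{prop}
The space $\widehat H(L,K)$ is an invariant of the framed oriented link.
\end{prop}
\begin{proof}
We must realize the cabled Markov moves equivariantly. For braid relations and conjugation, rigidity applies directly.

For stabilization, let $\sigma^{(n)}$ be the crossing of two cables. By Lemma \ref{lem-rel}(1) and (3), closing the last strand removes it and leaves the braid $\sigma_1\cdots\sigma_{n-1}$ on the first cable. Repeating this gives $\cap^n\sigma^{(n)}\cup^n\cong(\sigma_1\cdots\sigma_{n-1})^n$, which is the framing twist. The negative crossing is treated in the same way. Generically this isomorphism is the product of $n$ copies of the isomorphism in Lemma \ref{lem-rel}(3). Those have even shifts, so the product is symmetric. By rigidity it commutes with $B_n$.
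\end{proof}

\subsection{Invariance under blow-ups}
An oriented disc is \emph{positive} if its interior meets the link transversally and positively. A \emph{parallel blow-up} of sign $\pm$ performs $\pm1$ full twist along a positive disc, and adds the boundary of the disc to $L$ with framing $\pm1$. The disc may miss the link.

\begin{thm}\label{thm-blow}
If $(L_\pm,K_\pm)$ is obtained from $(L,K)$ by a parallel blow-up, then
\[
\widehat H(L_\pm,K_\pm)\cong\widehat H(L,K)\otimes H^*(\bJ,\Theta^{\pm1}).
\]
\end{thm}
\begin{proof}
\emph{Step 1: a local model.} Braid the link, keeping a small ball around the disc fixed. We may assume that the cabled link is the closure of a braid $\beta$ on $d$ strands, and that the disc meets the first $j$ of them. Let $I$ be its set of labels, and let $U$ be a set of $n$ new labels. Put $D=j+n$.

For $e\in\Z$, add $n$ strands next to the first $j$, and perform $e$ full twists on these $D$ strands. For $e=\pm1$ this gives the cable of the blown-up link. By Lemma \ref{lem-rel}(4) and Section \ref{subsec-twist}, the resulting system is computed from the composite
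\begin{equation}\label{eqn-local}
\cap^j\circ\G_e\circ\K,\qquad \K=\cap^{d-j}\beta\,\cup^d,\qquad \G_e=\cap^n(\det T_D)^e\,\cup^n .
\end{equation}
By rigidity and Lemma \ref{lem-JM}, this identification respects all the braid group actions. The functor $\G_e$ is central, and the braid group of $U$ acts on it as a central functor.

Let $\Phi$ be the cohomology of $\mathsf C(L,K)$. Let $\Phi_e$ be the corresponding cohomology for \eqref{eqn-local}, with only the averaging operator $\varepsilon$ of $U$ inverted.

\emph{Step 2: the maps.} By Lemmas \ref{lem-kos}(2) and \ref{lem-ginz}(1), $\G_0$ corresponds to a free sheaf on $\sH_j$, with a basis compatible with factorization. So the system for $e=0$ is $\F\boxtimes A^{\boxtimes n}$. Its extension is $\bF\boxtimes(y_*\OO_{\bC})^{\boxtimes n}$, since this satisfies (E1) and (E2). Using $\Lambda\subset H^*(\bC,\OO)^{\otimes n}$ and $\vartheta$, we obtain three maps
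\begin{equation}\label{eqn-maps}
\Phi\otimes\Lambda\to\Phi_0,\qquad
\Phi\otimes\Lambda^0\to\Phi_0\xrightarrow{\vartheta}\Phi_1,\qquad
\Phi_{-1}\oplus(\Phi\otimes\Lambda^{<g})\to\Phi_0 .
\end{equation}
They come from morphisms of central functors, so they commute with $\varepsilon_1,\dots,\varepsilon_m$. Because of the shift $t^{-c(I)}$, the map $\vartheta$ has the same degree as the section $\vartheta$ of $\Theta$.

By Corollary \ref{cor-theta}, it suffices to show that the maps \eqref{eqn-maps} are isomorphisms. We prove this for every closed braid $\beta$, cabled or not. We also allow each $a_i$ with $i\in I$ to be changed by an arbitrary integer independent of $e$.

\emph{Step 3: reduction to finite $y_i$ for $i\in I$.} We use induction on $|I|$. By Lemmas \ref{lem-res} and \ref{lem-restheta}, the maps induced on the residue at $i\in I$ are, up to nonzero scalars, the maps \eqref{eqn-maps} for the link without that component. The operator $\varepsilon$ induces the corresponding operator. So these induced maps are isomorphisms.

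By the five lemma we may therefore let all $a_i$ with $i\in I$ tend to $+\infty$. The colimit is the cohomology over $\A^I\times(\PP^1)^U$.

\emph{Step 4: reduction to a point.} The space $\A^I\times(\PP^1)^U$ is covered by the sets $V_{U'}$ with $U'\subset U$. On $V_{U'}$ our complex is the product of $\bF_{U'}$, which does not depend on $\K$, with the complex of \eqref{eqn-local} for the remaining strands. Hence both sides of \eqref{eqn-maps} are defined, as $\Z/2$-graded spaces, for any ind-coherent complex $\K$ on $X_j\times_\sG o$. They are homological functors of $\K$ that commute with direct sums, and the maps are natural. The restriction to $y_i=0$ for $i\in K$ can be absorbed into $\K$.

Residue fields generate the category of ind-coherent complexes. So, after extending scalars, we may assume that $\K$ is the skyscraper sheaf of a point. All terms vanish unless this point lies on $Y_j$, so assume that it does.

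Let $\NN$ and $\NN^+$ be the normal spaces to $Y_j$ at this point, in $X_j$ and $X_j^+$ respectively. We have an exact sequence $0\to\NN\to\NN^+\to\sT_j\to0$ and a map $\NN^+\to\sT$. For a central functor $\G$, base change shows that the kernel of $\cap^j\G\K$ is obtained from that of $\G$ by $!$-pullback and direct image along
\[
\sT_j[-1]\longleftarrow\NN^+[-1]\longrightarrow\sT[-1].
\]
On the Koszul dual side, we push $\mathbb K(\G)$ forward along $\sH_j\subset(\NN^+)^*$ and restrict it to the image of $\phi$.

By Lemma \ref{lem-kos}(1), this image lies in $\sH_j$ only if $\phi$ preserves the chain. Otherwise all terms vanish. If $\phi$ preserves the chain, then $E_j$ is an ideal $\II\in C^{[j]}$. The restriction then has a finite filtration with graded pieces
\[
\textstyle\bigwedge^b\NN\otimes\mathbb K(\G)|_{\phi|_\II},
\]
up to shifts. This filtration is natural in $\G$ and compatible with factorization in $U$. So it suffices to treat $\mathbb K(\G_e)|_{\phi|_\II}$.

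By Lemma \ref{lem-kos}(2), this is the direct image on $\A^U$ of $(\det T_D)^e$ from the fibre of $\Fl_{j,n}$ over $\II$. For $u\in U$, formula \eqref{eqn-a} gives $a_u=e(D+g-1)$. So, by Proposition \ref{prop-ext}, the extension is the direct image of $\Theta^e$, and the map $\vartheta$ is multiplication by the section $\vartheta$. Its cohomology is that of the fibre $\mathcal W_e|_\II$.

\emph{Step 5: the two symmetrizers.} Two groups act on $H(\mathcal W_e|_\II)$. The group $B_n$ acts by conjugation, and $\Sy_n$ acts by Lemma \ref{lem-ginz}(2). Both actions come from actions on the dg module on $Q_n\times\sH$ built from the lattice $\II$, whose cohomology sheaf is $\mathcal S_n$. They agree over the locus of distinct $y_u$. Hence they agree on the torsion-free sheaf $\mathcal S_n$.

Let $G$ be the kernel of the map from the free product $B_n*\Sy_n$ to $\Sy_n$. For $\gamma\in G$, the map $\gamma-1$ vanishes on cohomology sheaves. Any sufficiently long product of such maps is zero, because the variety has a finite affine cover by charts of finite global dimension. The same holds for subsets of $U$. Moreover, $G$ acts trivially on the torsion-free modules $M_{U'}$.

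So $G$ acts unipotently on the cohomology over each member of a finite cover of $(\PP^1)^U$. Hence it acts unipotently on $H(\mathcal W_e|_\II)$. On every composition factor, $\varepsilon$ is therefore the symmetrizer of $\Sy_n$, and the map
\[
H(\mathcal W_e|_\II)^{\Sy_n}\to H(\mathcal W_e|_\II)[\varepsilon^{-1}]
\]
is an isomorphism. By Proposition \ref{prop-geom}, its source is $H^*(\bJ,\Theta^e)$. Corollary \ref{cor-theta} now shows that the maps \eqref{eqn-maps} are isomorphisms.
\end{proof}

\begin{cor}\label{cor-unknot}
For the unknot $O_f$ with framing $f$, we have $\widehat H(O_f,\emptyset)\cong H^*(\bJ,\Theta^f)$.
\end{cor}
\begin{proof}
Apply Steps 4 and 5 with $I=\emptyset$ and $e=f$.
\end{proof}

\section{A categorification of the WRT invariant}\label{sec-main}

\subsection{Kirby moves}
\begin{lem}\label{lem-untie}
Let $L_1$ be a component of a framed oriented link. There is a sequence of full twists along positive discs after which $L_1$ has framing $+1$ and bounds a positive disc. This remains true if, after each twist, one adds to the link any closed braid that runs along the oriented boundary of the twisting disc.
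\end{lem}
\begin{proof}
A crossing change is a twist on two parallel strands, and a twist on one strand changes the framing. So we can make $L_1$ an unknot with framing $0$.

Choose a spanning disc, and collect its negative intersection points in a small lobe of it. The boundary of the lobe forms a negative clasp with the corresponding bunch of strands. At the clasp, $L_1$ and the bunch are parallel. One positive full twist on them undoes the clasp and raises the framing of $L_1$ to $+1$. The boundary of this last twisting disc meets the new spanning disc once, positively. So a closed braid running along it meets that disc positively.
\end{proof}

Let $M$ be obtained by surgery on $L$, so that $K$ becomes a framed oriented link in $M$. Let $b_\pm$ be the numbers of positive and negative eigenvalues of the linking matrix of $L$. By Corollary \ref{cor-theta}, the spaces $H^*(\bJ,\Theta^{\pm1})$ are graded lines.

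\begin{defn}\label{def-H}
We set
\[
H_{N,k}(M,K)=\widehat H(L,K)\otimes H^*(\bJ,\Theta)^{\otimes(-b_+)}\otimes H^*(\bJ,\Theta^{-1})^{\otimes(-b_-)}.
\]
\end{defn}

\begin{prop}\label{prop-kirby}
Up to isomorphism, $H_{N,k}(M,K)$ depends only on the pair $(M,K)$.
\end{prop}
\begin{proof}
By Theorem \ref{thm-blow}, it is unchanged by parallel blow-ups. These include the addition of a distant unknot with framing $\pm1$.

Consider a slide of some component over $L_1$, in which the parallel copy of $L_1$ has the orientation of $L_1$. After an isotopy, the band lies in a small ball. Apply Lemma \ref{lem-untie} by means of parallel blow-ups away from this ball. The discs remain positive for the link obtained by the slide, and the two blown-up links still differ by a slide over $L_1$.

Now $L_1$ has framing $+1$ and bounds a positive disc in both links. Blowing it down gives isotopic links \cite{FR}. This proves invariance under such slides. The slides with the opposite orientation are their inverses.

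An arbitrary blow-up, with either orientation of the new circle, is a composite of slides and the addition of a distant unknot. Any component of $L$ can be blown down after suitable blow-ups, so its orientation is immaterial. The result follows from Kirby's theorem \cite{Ki}, in its version for manifolds containing links \cite{RT}.
\end{proof}

\subsection{The Euler characteristic}
Write $\chi(L,K)=\chi_\zeta(\widehat H(L,K))$. Choose $\eta$ with $\eta^2=\zeta$, and with $\eta^r=1$ if $r$ is odd. Put $q=\zeta^N$.

\begin{lem}\label{lem-homfly}
The function $P(K)=\eta^{-(N-1)k|K|}\chi(\emptyset,K)$ is the $\mathfrak{sl}_N$ invariant of framed links colored by the vector representation, with $q^{1/2N}=\eta$. Here $|K|$ is the number of components.
\end{lem}
\begin{proof}
Let $[\beta]$ be the Euler characteristic of the fibre of $\F^\circ(\beta)$ at the origin. By \eqref{eqn-skein}, we have $q[\beta_+]-[\beta_-]=(q-1)[\beta_0]$. For the blackboard framing of a braid with $d$ strands and writhe $\mathrm{wr}$, formulas \eqref{eqn-nu} and \eqref{eqn-a} give $P=\eta^{(N-1)(\mathrm{wr}-kd)}[\beta]$. Hence
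\[
\eta P_+-\eta^{-1}P_-=(\eta^N-\eta^{-N})P_0 .
\]
A positive curl contributes $\zeta^{-g}=\eta^{N^2-1}$, and the unknot has the value $\sum_{b=0}^{N-1}\eta^{N(N-1-2b)}$. These relations determine the invariant.
\end{proof}

Let $\omega$ be the $PSU(N)$ Kirby color. It is the sum of the simple objects of level $k$ with highest weight in the root lattice, weighted by their quantum dimensions \cite{Bl,Le}. It can be written as a linear combination of closed braids in the solid torus. Put
\[
\langle L,K\rangle=\eta^{(N-1)k|K|}P(L(\omega)\cup K).
\]
A blow-up multiplies this by the nonzero number $\langle O_{\pm1}\rangle$. This is also true when strands of $K$ are involved. Indeed, with our choice of $\eta$, the twist of a color and the effect of encircling it by $\omega$ depend only on its highest weight modulo $r$. Every weight is congruent modulo $r$ to an element of the root lattice.

The WRT invariant is
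\[
\tau^{PSU(N)}(M,K)=\langle L,K\rangle\,\langle O_{1}\rangle^{-b_+}\langle O_{-1}\rangle^{-b_-}.
\]
Rescaling $\omega$ multiplies it by a constant to the power $b_1(M)$. We fix the scale by requiring $\langle O_1\rangle=\chi(O_1,\emptyset)$.

To compare $\chi$ with $\langle\ ,\ \rangle$, we express a full twist through ordinary link components. Let $\bJ^\zeta$ be the fixed locus of $\zeta\in\Gm$. The points of $\bJ$ are the fractional ideals of $\C[[s^N,s^k]]$ in $\C((s))$ that have the same index as the ring. Since $s^r=xy$ lies in the ring, such an ideal is fixed by $\zeta$ only if it is spanned by powers of $s$. So $\bJ^\zeta$ is finite.

For $\lambda\in\bJ^\zeta$, let $s^{\alpha_1},\dots,s^{\alpha_N}$ be its generators over $\C[[y]]$. Define functions $\rho_e$ on $\bJ^\zeta$ by
\[
1+(1-\zeta^k)\sum_{e\geq1}\rho_e(\lambda)X^e=\prod_{b=1}^N\frac{1-\zeta^{\alpha_b+k}X}{1-\zeta^{\alpha_b}X}.
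\]

\begin{lem}\label{lem-sep}
Every function on $\bJ^\zeta$ is a polynomial in $\rho_1,\dots,\rho_N$.
\end{lem}
\begin{proof}
It suffices to separate points. Since $\zeta^{ke}\neq1$ for $1\leq e\leq N$, these functions determine the first $N$ power sums of the $\zeta^{\alpha_b}$. Hence they determine the residues of the $\alpha_b$ modulo $r$.

Let $\gamma(i)$ be the least exponent occurring in $\lambda$ that is congruent to $i$ modulo $r$. Each $\alpha_b$ is of this form. We have $\gamma(i+k)=\gamma(i)+k$ if $i$ is the residue of some $\alpha_b$, and $\gamma(i+k)=\gamma(i)-N$ otherwise. So the residues determine $\lambda$ up to multiplication by a power of $s$, and the index fixes this power.
\end{proof}

Given a positive disc and $e\geq1$, let $\mu_e$ be the $0$-framed unknot that spirals $e$ times around the strands through the disc and then closes up. It is a closed braid running along the boundary of the disc. Let $\theta(\lambda)$ be the character of the fibre of $\Theta$ at $\lambda$, evaluated at $\zeta$.

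\begin{lem}\label{lem-loc}
Fix $(L,K)$ and a positive disc. There are numbers $\xi_\lambda$ with the following property. If we perform $b$ full twists along the disc and add $\mu_{e_1},\dots,\mu_{e_l}$ to $K$, then the value of $\chi$ becomes
\[
\sum_{\lambda\in\bJ^\zeta}\xi_\lambda\,\theta(\lambda)^b\,\rho_{e_1}(\lambda)\cdots\rho_{e_l}(\lambda).
\]
\end{lem}
\begin{proof}
Write the cabled link as $\cap^j\circ\K$, as in \eqref{eqn-local}. The direct image in $\cap^j$ factors through $Q_j$. So $\F_I$ is the direct image of a complex on $Q_j\times\A^I$, and the braid groups act on this complex. Its cohomology sheaf is coherent, and by Lemma \ref{lem-kos}(1) it is supported over $C^{[j]}$.

The same holds for each $S\subset I$. Over $\Gm^S$, the sheaf is the direct image of the line bundle of Proposition \ref{prop-link} under $(c_i)\mapsto\sum d_ic_i$. So, by the recipe (E1), these sheaves and the modules $M_S$ glue to a coherent sheaf $\mathcal H$ on a thickening of $\bC^{[j]}\times(\PP^1)^I$.

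Locally on $(\PP^1)^I$, the complex $\bF_I$ is the product of a free module with cohomology $M_S$ and of $\F_{I\setminus S}$. The hypercohomology spectral sequences of the second factors therefore glue. They give a spectral sequence from the higher direct images of $\mathcal H$ to the cohomology sheaf of $\bF_I$, and it is equivariant for the braid groups.

Push $\mathcal H$ forward along $(\PP^1)^I$, invert the $\varepsilon_i$, and filter by powers of the ideal of $\bC^{[j]}$. Then push forward to $\bJ$. We obtain a class $\xi$ in the Grothendieck group of equivariant coherent sheaves on $\bJ$, specialized at $t=\zeta$, with $\chi(L,K)=\chi(\bJ,\xi)$.

By Section \ref{subsec-twist}, a full twist multiplies $\xi$ by $\Theta$. In the same way, adding $\mu_e$ inserts the central functor $\cap\,\LL_{j+1}^e\cup$ at $y=0$, and twists by $t^{-ej}\OO(e\infty)$. Filter this functor by the cohomology sheaves of $\iota^!\iota_*$. The filtration is defined over $Q_j$, so it respects factorization and the braid groups. Its graded pieces are the tensor products with
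\[
R\Gamma\big(\PP(E_j/yE_j),\ t^{ka}\Omega^a\otimes\OO(e)\big)[a].
\]
On $\bC^{[j]}$, the bundle $t^{-j}(E_j/yE_j)\otimes\OO(\infty)$ is pulled back from $\bJ$, and its character at $\lambda$ is $\sum_b t^{\alpha_b}$. So adding $\mu_e$ multiplies $\xi$ by a virtual vector bundle on $\bJ$. By the fixed point formula on $\PP^{N-1}$, its character at $\lambda$ is the one-row Hall--Littlewood polynomial, which specializes to $\rho_e(\lambda)$.

By the localization theorem \cite{Th}, $\xi$ is a linear combination of the classes of the points of $\bJ^\zeta$. The lemma follows.
\end{proof}

\begin{prop}\label{prop-euler}
For all $(L,K)$ we have $\chi(L,K)=\langle L,K\rangle$.
\end{prop}
\begin{proof}
By Lemma \ref{lem-sep}, the functions $\theta^{\mp1}$ are polynomials in the $\rho_e$. So Lemma \ref{lem-loc} gives the following rule. The value of $\chi$ is unchanged if we perform $\pm1$ full twist along a positive disc, and add to $K$ a certain linear combination of unions of curves $\mu_e$. This combination does not depend on the link or on the disc.

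In particular, the rule holds for $\chi(\emptyset,-)$. Since $\omega$ is a combination of closed braids, it holds for $\langle L,K\rangle$ as well.

We now use induction on the number of components of $L$. The case $L=\emptyset$ holds by definition. By the rule and Lemma \ref{lem-untie}, we may assume that $L_1$ has framing $+1$ and bounds a positive disc. Blowing it down divides $\chi$ by $\chi(O_1,\emptyset)$, by Theorem \ref{thm-blow}. It divides $\langle L,K\rangle$ by $\langle O_1\rangle$, which is the same number.
\end{proof}

\subsection{The main theorem}
\begin{thm}\label{mainthm}
Let $N,k\geq2$ be coprime. Let $M$ be a closed connected oriented $3$-manifold, and let $K\subset M$ be a framed oriented link, possibly empty.
\begin{enumerate}
\item[(i)] The $\Gamma$-graded vector space $H_{N,k}(M,K)$ is finite-dimensional, and its isomorphism class is an invariant of $(M,K)$.
\item[(ii)] For every primitive $(N+k)$th root of unity $\zeta$, its Euler characteristic $\chi_\zeta$ equals $\tau^{PSU(N)}(M,K)$ at $q=\zeta^N$.
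\item[(iii)] If $M$ is the $f$-surgery on the unknot, then $H_{N,k}(M)\cong H^*(\bJ,\Theta^f)$ up to a shift.
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) follows from Propositions \ref{prop-ext} and \ref{prop-kirby}. Part (iii) is Corollary \ref{cor-unknot}. For (ii), apply Proposition \ref{prop-euler} to $(L,K)$ and to $O_{\pm1}$, and use Definition \ref{def-H}.
\end{proof}

\subsection{Examples}
We have $H_{N,k}(S^3)=\C$. The homology of $S^1\times S^2$ is the exterior algebra on $H^1(\bC,\OO)$. It has one odd generator of weight $b$ for each of the $g$ positive integers $b$ outside the semigroup $\langle N,k\rangle$. So our normalization of the WRT invariant is
\[
\tau(S^3)=1,\qquad \tau(S^1\times S^2)=\prod_{b\notin\langle N,k\rangle}(1-\zeta^b).
\]
For $(N,k)=(2,3)$ and $q=e^{2\pi i/5}$, the second number has absolute value $2\sin(2\pi/5)$. This is the square root of the global dimension of the Fibonacci category, as it should be.

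Deforming $\bC$ to a smooth curve shows that $\Theta^f$ has ungraded Euler characteristic $f^g$. Hence the lens space $L(f,1)$ has homology of dimension at least $|f|^g$. The WRT invariant takes only finitely many values on these manifolds. So $H_{N,k}$ is strictly stronger than its Euler characteristic.

\subsection{Future directions}
The next task is to make $H_{N,k}$ functorial under $4$-dimensional cobordisms. One would also like to attach categories to surfaces, and our construction suggests the derived category of $\bJ$ for the torus. Finally, when $N$ and $k$ are not coprime, the curve has several points at infinity. The first case is the node $x^2=y^2$, and it would be interesting to compare the resulting theory with Heegaard Floer homology.

\end{document}
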